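# Estimating edit distance, and the edit distance to any context-free language, with $n^{1/2+o(1)}$ queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that edit distance can be estimated within $\varepsilon n$ by reading $n^{1/2+o(1)}$ letters. The same holds for the edit distance to any fixed context-free language. For the longest common subsequence of $k$ strings the bound is $n^{1-1/k+o(1)}$. All three exponents are optimal. We also show that every context-free language is testable with $o(n)$ queries in Hamming distance.

## 1. Introduction

A query reveals one letter. Algorithms know the input lengths and must succeed with probability $2/3$. We count queries only and make no claim about running time.

**Edit distance.** Batu et al. [3] proved that distinguishing distance at most $d$ from distance $\Omega(n)$ takes $\Omega(\sqrt d)$ queries. For distances linear in $n$, the best upper bounds need a growing approximation factor.

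- Goldenberg, Kociumaka, Krauthgamer and Saha [9] use $n^{1/2+o(1)}$ queries for factor $2^{O(\sqrt{\log n})}$.
- Andoni, Krauthgamer and Onak [2] obtain factor $(\log n)^{O(1/\delta)}$ from $n^\delta$ queries to one string, the other being known. In that model they prove that a constant factor needs $n^{\Omega(1/\log\log n)}$ queries.

The recent $(1+\varepsilon)$-approximations of Mao and Rubinstein [11] and OpenAI [12] concern running time, which they reduce to $n^2/2^{\log^{\Omega(1)}n}$ and $n^{1+o(1)}$. To my knowledge, no bound of $n^{1-\Omega(1)}$ queries was known for additive error $\varepsilon n$.

**Context-free languages.** Alon, Krivelevich, Newman and Szegedy [1] gave a context-free language that needs $\Omega(\sqrt n)$ queries to test. Sublinear testers are known for special languages, notably the Dyck languages, where the exponent is $2/5$ [6, 10, 14]. Jackman, Palit and Raskhodnikova [10] ask, for Hamming distance, whether $\sqrt n$ is the worst case or whether some context-free language needs polynomially more queries, "perhaps even linear in $n$". I know of no earlier general $o(n)$ bound in either Hamming or edit distance.

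**Theorem 1.** Fix $k\ge2$, $\varepsilon>0$ and $\alpha_1,\dots,\alpha_k\ge0$ with sum 1. The length of the longest common subsequence (LCS) of $k$ strings of length at most $n$ can be estimated within $\varepsilon n$ by nonadaptively reading
$$n^{1-\alpha_j+O(\log\log\log n/\log\log n)}$$
letters of the $j$-th string. Conversely, for small $\varepsilon$ and an alphabet of constant size, any adaptive algorithm reading at most $q_j$ letters of the $j$-th string has $q_1\cdots q_k=\Omega(n^{k-1})$. For $k=2$, both statements also hold for edit distance.

The case $\alpha=(1,0)$ matches the lower bound of [2] up to a factor $O(\log\log\log n)$ in the exponent.

**Theorem 2.** For every nonempty context-free language $\mathcal L$ and all $\varepsilon,\delta>0$, the edit distance from a word of length $n$ to $\mathcal L$ can be estimated within $\varepsilon n$ with $O(n^{1/2+\delta})$ nonadaptive queries. For some $\mathcal L$, even distinguishing distance 0 from distance $\Omega(n)$ needs $\Omega(\sqrt n)$ queries.

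**Theorem 3.** For every context-free language $\mathcal L$ and $\varepsilon>0$, the Hamming distance to $\mathcal L$ can be estimated within $\varepsilon n$ with $o(n)$ nonadaptive queries.

Theorem 2 determines the exponent in the edit-distance version of the question in [10]. Theorem 3 rules out the linear alternative in the original version. It does not determine the worst-case Hamming exponent, which remains open.

**Method.** The starting point is the idea of Ben-Eliezer and Canonne [4] for order patterns. A witness made of $k$ independently shifted parts costs $n^{1-1/k}$ queries, and sampling whole intervals makes nearby entries count as one part. We apply this at every scale. An alignment splits into $B$ pieces of $k$ intervals each, so sampling intervals at a rate near $B^{-1/k}$ catches some complete pieces. A piece of a parse tree has two intervals, which gives the exponent $1/2$. Our lower bound for $k$ strings adapts their planting argument.

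The difficulty is that the best alignment can overfit the sample. We use the observation of [11] that alignments are nearly straight at most scales. As in [12], we combine it with online learning on a tree, where expensive calls refer only to earlier rounds. The sampling scheme and the treatment of grammars are new.

Notation is local to each section, except that Sections 3 and 4 use Section 2.1. Throughout, $n$ is large.

## 2. Estimating the best chain of boxes

### 2.1 Statement

Fix $k\ge1$, $\eta\in(0,1)$ and $\alpha_j\ge0$ with sum 1. A *box* is a pair $\beta=(u,v]$ with $u\le v$ in $\mathbb Z^k$. Its *sides* are the intervals $(u_j,v_j]$ and its size is $|\beta|=\|v-u\|_1$. The distance between two boxes is $\|u-u'\|_1+\|v-v'\|_1$. Boxes $(u^i,v^i]$ form a *chain inside* $\beta$ if $u\le u^1\le v^1\le u^2\le\dots\le v$.

A *score* is a 2-Lipschitz function $F$ on boxes with $0\le F(\beta)\le|\beta|$ and $F(\beta)\ge\sum F(\beta_i)$ for every chain $(\beta_i)$ inside $\beta$. Put
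$$B=\lceil(\log_2n)^{1/20}\rceil,\qquad H=\lceil\log_Bn\rceil,\qquad L_\ell=B^{40+\ell}.$$
Then $B^{19}\le H\le B^{20}$.

A *state of level $\ell$* is a box of size at most $3L_\ell$ with corners in $B^\ell\mathbb Z^k$. A state $s$ is *thin* if some side is shorter than $\eta|s|$. Let $\mathrm{cl}_\ell\beta$ be $\beta$ rounded outward to $B^\ell\mathbb Z^k$. Write $\mathrm{cl}\,\beta$ for the state $\mathrm{cl}_\ell\beta$, where $\ell\ge0$ is least with $|\beta|\le L_\ell$. Its size is $(1+o(1))|\beta|$.

**Proposition 4.** Let $F$ be a score. Let $\rho$ be an oracle on states with $0\le\rho\le F$, and $\rho=F$ at level 0. Given a box $\beta$ of size $O(n)$, an algorithm outputs $X$ such that, with probability $1-n^{-100}$, we have $0\le X\le F(\beta)$ and
$$X\ge\sum_i x_i-(3\zeta+o(1))|\beta|$$
for every chain $(m_i)$ inside $\beta$ and all $x_i,\zeta\ge0$ satisfying:

- **(a)** $x_i\le F(m_i)$ if $|m_i|\le L_0$, and $x_i\le\rho(\mathrm{cl}\,m_i)+\zeta|m_i|$ otherwise;
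- **(b)** $\sum_{m_i\text{ inside }s}x_i\le\rho(s)+\zeta|s|$ for every thin state $s$ of positive level.

The queried states lie inside $\mathrm{cl}\,\beta$ and depend only on the random bits. The expected number of distinct $j$-th sides of queried level-$\ell$ states is at most $\Xi\cdot(1+|\beta|/L_\ell)^{1-\alpha_j}$, where $\Xi=n^{O(\log\log\log n/\log\log n)}$.

Let $h$ be the level of $\mathrm{cl}\,\beta$. If $h=0$, output $\rho(\beta)$. Otherwise $h\le H$ and $L_h\le B|\beta|$. We define a deterministic recursion, show that it is accurate, and evaluate it by sampling.

### 2.2 The recursion

Put $\sigma=B^{-7}$ and $T=\lceil H/B\rceil$. At level $\ell$ write $f=F/(3L_\ell)$ and $\tilde\rho=\rho/(3L_\ell)$. Both lie in $[0,1]$.

Let $s=(u,v]$ have level $\ell\ge1$. Take a chain $m_1,\beta_1,\dots,m_B,\beta_B$ inside $s$ with $|m_i|\le L_\ell$ and $|\beta_i|\le2L_{\ell-1}$, where any term may be absent. The list of the states $\mathrm{cl}_\ell m_i$ and $\mathrm{cl}_{\ell-1}\beta_i$ is an *action* $a$. The states $\mathrm{cl}_{\ell-1}\beta_i$ are its *children*. For a function $V$ on states put
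$$Q_V(a)=\sum_i\tilde\rho(\mathrm{cl}_\ell m_i)+\frac1B\sum_iV(\mathrm{cl}_{\ell-1}\beta_i)-B^{-30}.$$
The last term pays for rounding, so $Q_f(a)\le f(s)$. Over all actions, $s$ has $B^{O(1)}$ children.

An action is *straight* if:

- $s$ is not thin and $|s|\ge L_\ell/2$;
- all $m_i$ are absent and all $\beta_i$ are present;
- the $i$-th child is within distance $\sigma L_{\ell-1}/2$ of $(u+\frac{i-1}B(v-u),\,u+\frac iB(v-u)]$.

There are $B^{O(B)}$ straight actions. Let $C_i$ be the set of their $i$-th children, and put
$$U_V=\frac1B\sum_i\max_{C_i}V-\sigma-B^{-30},$$
or $U_V=0$ if there is no straight action. Since $f$ varies by at most $\sigma$ on $C_i$,
$$U_f\le f(s),\qquad Q_V(a)\le U_V+\sigma\quad\text{for all }V\text{ and straight }a.\tag{1}$$

Set $V^0=0$. For $t\ge1$, set $V^t=f$ at level 0. At higher levels, writing $Q^t,U^t$ for $Q_{V^t},U_{V^t}$, set
$$b^t=\max\{\tilde\rho(s),\,U^t,\,\max_aQ^{t-1}(a)\},\qquad g^t(a)=\min\{\sigma,(Q^t(a)-b^t)_+\},$$
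$$V^t(s)=b^t+\sum_{a\text{ straight}}\pi^t(a)g^t(a).$$
Here $\pi^t$ is the distribution on straight actions proportional to $\exp(B^4\sum_{t'<t}g^{t'}(a))$.

Induction on the level gives $0\le V^t\le f$. It also shows that $V^t$ is nondecreasing in $t$. Indeed, if this holds for the children, then $b^t$ is nondecreasing and
$$V^t(s)\le\max\{b^t,\max_aQ^t(a)\}\le b^{t+1}\le V^{t+1}(s).$$

Let $\bar V=\frac1T\sum_{t=1}^TV^t$. We claim that
$$\bar V(s)\ge Q_{\bar V}(a)-\begin{cases}1/T&\text{for every }a,\\ O(B^{-3}\log B)/T&\text{for straight }a.\end{cases}\tag{2}$$
The first bound follows from $V^t(s)\ge Q^{t-1}(a)$.

For the second, (1) gives $b^t+g^t(a)\ge Q^t(a)$. Also $g^t(a)\le b^{t+1}-b^t$, so $\sum_tg^t(a)\le1$. Now use the Hedge argument [7], with $\nu=B^4\sigma=B^{-3}$. In round $t$ the logarithm of the total weight grows by at most $(e^\nu-1)\langle\pi^t,g^t\rangle/\sigma$. It starts at $O(B\log B)$ and ends at no less than $B^4\sum_tg^t(a)$. Hence
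$$\sum_t\langle\pi^t,g^t\rangle\ge(1-\nu)\sum_tg^t(a)-O(B^{-3}\log B),$$
which proves (2).

### 2.3 Accuracy

Take a chain as in the proposition and discard its boxes of size 0. Insert boxes of size 1 with $x_i=0$ so that it runs without gaps between the corners of $\beta$. Let $P$ traverse the diagonals of its boxes at unit $\ell_1$-speed, and continue $P$ at unit speed until time $L_h$.

A *window of level $\ell$* is a time interval $J=(iL_\ell,(i+1)L_\ell]\subseteq(0,L_h]$. Let $S(J)$ consist of the boxes of size at most $L_\ell$ that end during $J$. They are consecutive, because a longer box ending during $J$ must be the first to do so. If $S(J)\ne\emptyset$, let $s(J)$ be $\mathrm{cl}_\ell$ of their bounding box. For the top window this is $\mathrm{cl}\,\beta$.

Let $J_1,\dots,J_B$ be the subwindows of $J$. Then $S(J)$ consists of the sets $S(J_i)$, each preceded by at most one box of size in $(L_{\ell-1},L_\ell]$. This defines an action $a(J)$ at $s(J)$.

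Put $\Delta=\sigma L_{\ell-1}/100$. Call $J$ *smooth* if:

1. $J\subseteq(0,|\beta|]$;
2. every box whose time interval meets the closure of $J$ has size at most $\Delta$;
3. at the ends of the $J_i$, the path $P$ is within $\Delta$ of its linear interpolation across $J$.

For smooth $J$, the corners of $s(J)$ and $s(J_i)$ are within $2\Delta$ of the corresponding points of $P$. So $a(J)$ is straight unless $s(J)$ is thin.

We bound the total length, over all levels, of nonsmooth windows with $S(J)\neq\emptyset$.

- Condition 1 fails for at most one of them per level. These contribute $O(L_h)$.
- If a box $m$ violates condition 2, the closure of $J$ contains an end of $m$, and $L_\ell<100B|m|/\sigma$. There are at most four such windows per level. Summing over $m$ gives $O(B|\beta|/\sigma)$.
- Let $z_\ell$ be the mean velocity of $P$ on the level-$\ell$ window containing a uniformly random time. Then $z_h,\dots,z_0$ is a martingale, so $\sum_\ell\mathbb E\|z_{\ell-1}-z_\ell\|_2^2\le1$. On a window violating condition 3, the mean of $\|z_{\ell-1}-z_\ell\|_2^2$ is $\Omega(\sigma^2/B^2)$. These windows contribute $O(B^2L_h/\sigma^2)$.

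The total is $O(B^{16}L_h)$.

Apply (2), multiplied by $3L_\ell$, from the top window downward. Stop when $S(J)=\emptyset$, when $s(J)$ is thin, or at level 0. The stopping windows are disjoint, and their states have total size at most $2|\beta|$. Use $\bar V\ge\tilde\rho$ and (b) at thin states. Use (a) at level 0 and for the boxes $m_i$ in the actions. We obtain
$$3L_hV^T(\mathrm{cl}\,\beta)\ge\sum x_i-3\zeta|\beta|-O\Big(HB^{-30}+\frac{HB^{-3}\log B+B^{16}}T\Big)L_h.$$
The last term is $O(B^{-2}\log B)L_h=o(|\beta|)$. In the other direction, $3L_hV^T(\mathrm{cl}\,\beta)\le F(\beta)+4kB^h$.

It therefore suffices to estimate $3L_hV^T(\mathrm{cl}\,\beta)$ within 1, subtract $4kB^h+1$, and take the positive part.

### 2.4 Sampling

For each level $\ell$, coordinate $j$ and interval $K=(iL_\ell,(i+1)L_\ell]$, draw an independent uniform $\omega(\ell,j,K)\in[0,1]$. Put $q=\lceil\log_2B\rceil$ and $p_d=\min\{1,q^216^d/B\}$ for $d\ge0$.

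Suppose the level-$\ell$ state $s=(u,v]$ has a straight action. Let $K_{ij}$ be the level-$(\ell-1)$ interval containing $u_j+i(v_j-u_j)/B$. Define
$$\xi_{id}=\prod_j\mathbf 1\big[\omega(\ell-1,j,K_{ij})\le p_d^{\alpha_j}\big].$$
Its mean is $p_d$. Every side of $s$ has length at least $\eta L_\ell/2$. So, for fixed $d$, the variables $\xi_{id}$ with $i$ in one residue class modulo $\lceil2/\eta\rceil$ are independent.

Define estimates $\hat V^{t,e}$, where $e\ge0$ is a precision index. They are 0 if $t=0$ or $e=0$. Otherwise they are exact at level 0. At higher levels, use the formulas of Section 2.2 with two changes.

- All quantities from rounds $t'<t$ are computed from $\hat V^{t',e}$ at all children.
- Up to constants, $U^t$ and the straight $Q^t(a)$ are averages $\frac1B\sum_i z_i$, where $z_i$ is one value or a maximum of values of $V^t$ on $C_i$. Let $z_i^e$ be the same expression in $\hat V^{t,e}$. Replace the average by the multilevel estimator (compare [8])
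$$\frac1B\sum_{d=0}^{e-1}\sum_i\frac{\xi_{id}}{p_d}\big(z_i^{e-d}-z_i^{e-d-1}\big).\tag{3}$$

**Error.** We prove by induction on $\ell$ that, for a constant $\kappa$,
$$\|\hat V^{t,e}(s)-V^t(s)\|_{L^q}\le\kappa^\ell(2T)^t2^{-e}\qquad(t\le T).$$
This is clear if $\ell$, $t$ or $e$ is 0. Put $\Lambda=\kappa^{\ell-1}(2T)^t2^{-e}$. By the choice of $q$, a maximum over $B^{O(1)}$ children increases an $L^q$ bound by only a constant factor.

Let $\delta$ be the largest error of a child in a round before $t$. Then $\|\delta\|_{L^q}=O(\Lambda/T)$. Each earlier $g^{t'}(a)$ has error at most $2\delta$, so $\pi^t$ has $\ell_1$-error at most $4B^4T\delta$. Since gains lie in $[0,\sigma]$, earlier rounds contribute $O(\Lambda)$.

Next condition on the variables $\omega$ of levels below $\ell-1$. This fixes all child estimates. The conditional mean of (3) is $\frac1B\sum z_i^e$, whose error has norm $O(\Lambda)$. The $d$-th term does not fluctuate if $p_d=1$. Otherwise Bernstein's inequality, applied in each residue class, bounds the conditional $L^q$ norm of its fluctuation by
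$$O\big(q/\sqrt{Bp_d}\big)\cdot\max_i|z_i^{e-d}-z_i^{e-d-1}|.$$
The first factor is $O(4^{-d})$ and the second has norm $O(2^d\Lambda)$. Summing over $d$, each average has error $O(\Lambda)$.

The exact weights $\pi^t$ are deterministic. So the triangle inequality handles the sum over actions, with no union bound. This completes the induction.

Since $(2T)^T=2^{O(H)}$, some $e=O(H)$ gives the required accuracy with probability $0.9$. Take the median of $O(\log n)$ runs.

**Queries.** Fix $j$ and follow a sequence of calls from level $h$ to level $\ell$. At most $T$ steps decrease $t$. Every other step requires some $\xi_{id}=1$, and the values $d$ along the sequence sum to at most $e$.

Record the kind of each step. For a sampled step, record $d$ and $K_{ij}$. For any other step, record the interval of the child's level that contains the left end of its $j$-th side. Each interval has $O(B)$ possibilities given the previous one, so there are $B^{h-\ell}2^{O(H)}$ records. Each occurs with probability at most
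$$\prod p_d^{\alpha_j}\le q^{2H}16^eB^T\cdot B^{-\alpha_j(h-\ell)}.$$
The last interval leaves $B^{O(1)}$ possibilities for the $j$-th side of a state queried by that call. As $q^{2H}2^{O(H)}=n^{O(\log\log\log n/\log\log n)}$, Proposition 4 follows. ∎

## 3. Proof of Theorem 1, and the lower bound in Theorem 2

**Upper bound.** Give each $k$-tuple of letters a weight in $[0,1]$. Let $F(\beta)$ be the largest total weight of a sequence of position tuples in $\beta$ that increases strictly in every coordinate. Tuples with a position outside the strings have weight 0. This is a score.

Weight 1 on constant tuples and 0 on the others gives LCS. For $k=2$, weight 1 on equal pairs and $1/2$ on unequal pairs gives $\mathrm{ed}(x,y)=|x|+|y|-2F$.

Set $\rho=0$ above level 0, and answer level-0 queries by reading the sides. The tuples of an optimal alignment form a chain satisfying (a) and (b) with $\zeta=\eta$. Apply Proposition 4 with $\eta=\varepsilon/(4k)$. By Markov's inequality, we may abort whenever a query count exceeds its expected bound by a large constant factor.

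**Lower bound.** Fix a large constant $K=K(k)$. Given bits $y^j_i$, let the $i$-th letter of string $j$ be $i\bmod K$ if $y_i^j=1$, and a private letter $\#_j$ otherwise.

In the NO distribution all bits are independent and fair. Cut the strings into periods of length $K$. A common subsequence splits into at most $k\lceil n/K\rceil$ runs, in each of which every string stays in one period. Extend each run to the diagonal segment between its first and last tuples. These segments are disjoint in every string, so they contain at most $n$ tuples.

There are $\exp(O_k(n\log K/K))$ such systems of segments. In a fixed system, each tuple is a match independently with probability $2^{-k}$. Hoeffding's inequality and a union bound give $\mathrm{LCS}\le1.5\cdot2^{-k}n$ with probability $1-o(1)$.

In the YES distribution, following [4], choose independent uniform shifts $s_j\in[0,n/10]\cap K\mathbb Z$. For each $i\le0.9n$, condition the tuple $(y^j_{i+s_j})_j$ on having an even number of zeros. It is then a match with probability $2^{1-k}$. So $\mathrm{LCS}\ge1.7\cdot2^{-k}n$ with probability $1-o(1)$.

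Until an algorithm reads a whole planted tuple, it sees independent fair bits. Its advantage is therefore at most the probability that its queries on a NO input contain a tuple planted by independent shifts. This is at most $q_1\cdots q_k(10K/n)^{k-1}$.

For edit distance, use the bits themselves as letters. By counting, independent random strings have distance at least $cn$ with probability $1-o(1)$, for some $c>0$. Use shifts in $[0,cn/10]$ and plant $(1-c/10)n$ equal pairs. The distance is then at most $cn/5$, and the same argument applies. ∎

For Theorem 2, take the language $\{uu^Rvv^R:u,v\in\{0,1\}^*\}$ of [1]. It has at most $(m+1)2^{m/2}$ words of length $m$, so a uniform word is at edit distance $\Omega(n)$ from it with high probability. For even $n$, generate a member by choosing $|u|$ uniformly and then choosing uniform letters. Two given positions are mirror images for at most two values of $|u|$. So $q$ queries give advantage $O(q^2/n)$.

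## 4. The upper bound in Theorem 2

### 4.1 Grammars and paths

Let $w$ be the input, padded on both sides with dummy letters. Use a grammar with start symbol $S$ and rules of the forms $A\to A'A''$, $A\to a$ and $A\to$ empty, in which every nonterminal derives a word. Add a nonterminal $E$ deriving the empty word, and rules $A\to AE\mid EA$ for all $A$. Constants may depend on the grammar.

Let $d(A,I)$ be the edit distance from $w_I$ to the language of $A$. Let $c(A;A',A'')$ be the least number of terminals in a form $xA'yA''z$ derived from $A$, or $\infty$ if there is none.

A *component* is a class of mutually reachable nonterminals. It is *branching* if $c(A;A,A)<\infty$ for its members. Let $c_0$ bound the number of terminals needed to pass from a nonterminal to one that it reaches.

There is a binary tree $\tau$, labelled by nonterminals with root $S$, whose leaves are the positions of $w$ and whose cost is at most $d(S,(0,n])$. Here an inner node costs $c$ of its own and its children's labels, and a leaf costs $d$. To obtain $\tau$, take an optimal derivation and alignment, attach an $E$-leaf for each deleted letter of $w$, and contract away the parts containing no letter of $w$.

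A node's *span* is its interval of leaves, and its *size* is their number. The nodes of a nonbranching component form downward paths whose tops have disjoint spans.

For a component $\mathcal C$ define
$$d_{\mathcal C}(I,J)=\min\{\mathrm{ed}(x,w_I)+\mathrm{ed}(y,w_J):A\Rightarrow^*xA'y,\ A,A'\in\mathcal C\},$$
$$F_{\mathcal C}(I\times J)=(|I|+|J|-d_{\mathcal C}(I,J)-c_0)_+.$$
Orient the second coordinate from right to left. Then $F_{\mathcal C}$ is a score: derivations can be joined at cost $c_0$ each, and the letters between them deleted. Its restrictions to boxes with one side empty are one-dimensional scores.

Suppose we have a table $D\ge d$ that is exact on intervals of length at most $L_0$. For a node $y$, let $D(y)$ be its entry at the label of $y$ and the interval $\mathrm{cl}(\mathrm{span}\,y)$. Let $c_1$ be $c_0$ plus the largest finite value of $c$. Apply Proposition 4 in two stages, reading level-0 states exactly.

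1. Take $k=1$ and the score $F_{\mathcal C}(I\times\emptyset)$. Let $\rho(I)$ be the maximum of 0 and the numbers $|I|-D(A'',I)-c_1$, over all $A''$ with $c(A;A'',A')<\infty$ for some $A,A'\in\mathcal C$. Call the output $X_1(I)$. Define $X_2(J)$ symmetrically.
2. Take $k=2$, $\alpha=(\frac12,\frac12)$, the score $F_{\mathcal C}$, and $\rho(I\times J)=\max\{X_1(I),X_2(J)\}$. With output $X$, put $G_{\mathcal C}(I,J)=|I|+|J|-X$.

When these runs succeed, $G_{\mathcal C}\ge d_{\mathcal C}$ and the following holds.

**Lemma 5.** Consider a downward path in a labelled tree with all labels in $\mathcal C$, and omit its last node. Suppose the subtrees $y$ hanging from it cover $I$ on the left and $J$ on the right. For every box $\beta\supseteq I\times J$,
$$G_{\mathcal C}(\beta)\le\text{cost of the path}+\sum_yD(y)+(|\beta|-|I|-|J|)+O(\eta|\beta|+1).$$

*Proof.* Each hanging subtree gives a box with one empty side, and these boxes form a chain. Greedily merge consecutive boxes into groups of size at most $L_0$, leaving larger boxes alone. This leaves $O(1+|\beta|/L_0)$ boxes $m$.

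Give a group the value $x=F_{\mathcal C}(m)$. Give the box of a larger subtree $y$ the value $x=(|m|-D(y)-c_1)_+$. In both cases $|m|-x$ is at most the corresponding path costs and values $D(y)$, plus $O(1)$.

It remains to check (a) and (b) for stage 2 with $\zeta=3\eta$. For large boxes, (a) follows from the guarantee of stage 1 for a one-box chain. For (b), project the boxes inside a thin state $s$ to its long side. Discard the large boxes on the short side, and give each group the score of its projection. This loses at most $2\eta|s|$, and stage 1 applies to the projected chain. ∎

If each $D(A,I)$ costs at most $Q|I|^{1/2}$ expected queries, with $Q\ge1$, then $X_1(I)$ and $X_2(I)$ cost $n^{o(1)}Q|I|^{1/2}$. Stage 2 requests $n^{o(1)}(1+|\beta|/L_\ell)^{1/2}$ sides at level $\ell$, each of length $O(\min\{L_\ell,|\beta|\})$. So
$$G_{\mathcal C}(\beta)\text{ costs }n^{o(1)}Q|\beta|^{1/2}\text{ expected queries.}\tag{4}$$

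### 4.2 The algorithm

Fix a large integer $M$. Choose $i\in\{1,\dots,M\}$ uniformly, put $W=M^{-2i}$, and choose $\theta\in[W,2W)$ uniformly. For $r\ge0$ set
$$b_r=\lceil n^{\theta+rW}\rceil,\qquad K_r=n^{\theta+rW+W/M},\qquad\eta=W/M,\qquad R=\lceil M^{-1/4}/W\rceil.$$
An interval $I$ is *short* if $|I|\le2K_0$. It has *rank* $r$ if $2K_r<|I|\le2K_{r+1}$. In that case its *blocks* are the intervals $(jb_r,(j+1)b_r]$ inside it.

We define tables $D^0\ge D^1\ge\dots\ge D^R\ge d$. Entries have private random bits and are evaluated only on request. Short intervals are read and evaluated exactly. For other intervals, $D^0(A,I)$ is the trivial bound $|I|+d(A,\emptyset)$. Let $G^t$ be built from $D^t$ as above.

Fix $(A,I)$ of rank $r$ and a round $t\ge1$. A *plan* reduces $(A,I)$ by the following steps until every pair is finished.

- **Trim.** Pass to a subinterval and a reachable label. Pay $c_0$ plus the number of letters removed.
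- **Split.** Replace $(A',I_1I_2)$ by $(A_1,I_1)$ and $(A_2,I_2)$. Pay $c(A';A_1,A_2)$, which must be finite.
- **Path.** Replace $(A',I_1I'I_2)$ by $(A'',I')$, where $A',A''$ lie in one component $\mathcal C$. Round $I_1,I_2$ outward to multiples of $b_r$. Pay $G^{t-1}_{\mathcal C}$ of the rounded pair, plus $4b_r+2c_0$.
- **Old leaf.** Finish $(A',I')$ by paying $|I'|+d(A',\emptyset)$. If $|I'|\ge b_r$, one may instead pay $D^{t-1}(A',\mathrm{cl}\,I')+|\mathrm{cl}\,I'|-|I'|$.
- **Fresh leaf.** Finish $(A,b)$ for free, where $b$ is a block.

Let $P^t(Z)$ be the least price of a plan whose set of fresh blocks is $Z$. The feasible sets $Z$ do not depend on $t$, and
$$d(A,I)\le P^t(Z)+\sum_{b\in Z}d(A,b).\tag{5}$$

We choose among these sets by optimistic mirror descent [13]. Let $v^t_b=D^t(A,b)$ and $\lambda=b_r\sqrt M$, and let $y^1$ be the all-ones vector. For a distribution $\pi$ on feasible sets put $z_b=\Pr_\pi[b\in Z]$. Let $\pi^t$, with vector $z^t$, minimize
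$$\mathbb E_\pi P^t+\langle z,v^{t-1}\rangle+\tfrac\lambda2\|z-y^t\|_2^2,$$
and put $y^{t+1}=z^t-(v^t-v^{t-1})/\lambda$.

By (5), $\Phi^t=\mathbb E_{\pi^t}P^t+\langle z^t,v^t\rangle$ is at least $d(A,I)$. Estimate $\Phi^t$ within $\eta|I|$ by evaluating $v_b^t$ at $O(\eta^{-2}\log n)$ uniform blocks. Add $\eta|I|$, and let $D^t(A,I)$ be the minimum of the result and $D^{t-1}(A,I)$.

The output is $D^R(S,\mathrm{cl}(0,n])$. Only $O(n^4)$ entries of all the tables can be requested. So with high probability all estimates succeed, and we assume that they do. In particular, the output is at least the true distance minus $o(n)$.

**Queries.** Requests do not depend on $w$. An entry makes $n^{O(W)}$ requests to earlier rounds, on intervals and boxes of size $O(|I|)$. It makes $O(\log n)$ requests in its own round, and this recursion has constant depth. By (4), an entry of round $t$ costs $n^{O((t+1)W)}|I|^{1/2}$ expected queries, with an absolute constant in the exponent. The total is $n^{1/2+O(M^{-1/4})}$.

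**Regret.** Fix a feasible $Z$ with indicator vector $z^*$, and put $\Delta=v^t-v^{t-1}$. Optimality of $\pi^t$ and the definition of $y^{t+1}$ give
$$\mathbb E_{\pi^t}P^t-P^t(Z)+\langle z^t-z^*,v^{t-1}\rangle\le\tfrac\lambda2\big(\|z^*-y^t\|^2-\|z^*-z^t\|^2\big),$$
$$\langle z^t-z^*,\Delta\rangle=\tfrac\lambda2\big(\|z^*-z^t\|^2-\|z^*-y^{t+1}\|^2\big)+\|\Delta\|^2/(2\lambda).$$
Each $v^t_b$ is nonincreasing and lies in $[0,2b_r]$. Adding the two relations and summing over $t$ gives
$$\sum_t\Phi^t\le\sum_t\Big(P^t(Z)+\sum_{b\in Z}v_b^t\Big)+\tfrac{\sqrt M}2\big(|I|-b_r|Z|\big)+\frac{2|I|}{\sqrt M}.\tag{6}$$

### 4.3 Comparison with the optimal tree

An *$r$-atom* is a maximal node of $\tau$ of size at most $K_r$. We recursively define *tasks* $(A,I)$, starting from the output entry. Each task comes with a node $x$ whose label is in the component of $A$, and with a *core*. There are two kinds.

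- The core is $\mathrm{span}\,x$, the interval $I$ is its closure $\mathrm{cl}(\mathrm{span}\,x)$, and $A$ labels $x$.
- The core is $I$, which is a block inside $\mathrm{span}\,x$.

For a task of rank $r$, the size of $x$ will lie in $(K_r,2K_{r+1}]$. Trim $I$ to the union of the $r$-atoms inside its core. This removes $o(|I|)$ letters.

Contract $\tau$ to the tree $\tau_I$ whose leaves are these atoms. An inner node keeps its children and its cost unless its span leaves the core. In that case call it *cut*. Its new cost is $O(1)$.

Call an atom *good* if its size is at least $b_r/\eta$, its label is in the component of $A$, and that component is branching. Let $\mathrm{bad}(I)$ be the total size of the other atoms, which we call bad.

Mark an inner node of $\tau_I$ if it has zero or two inner children, a good atom as a child, or an inner child in another component. At most two nodes without inner children are cut, and the others have size above $K_r$. So the inner nodes form $O(|I|/K_r)$ branches. Each branch changes component $O(1)$ times, and there are at most $\eta|I|/b_r$ good atoms. Hence $O(\eta|I|/b_r)$ nodes are marked.

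Build a plan as follows.

- Use a split at each marked node and a path step for each maximal unmarked path.
- Use an old leaf for each bad atom attached to a marked node.
- Trim each good atom to its complete blocks with label $A$. Split it into fresh leaves at price $c(A;A,A)$ per block.

Let $Z$ be the resulting set of fresh blocks. Lemma 5 gives
$$P^t(Z)\le\mathrm{cost}(\text{inner nodes of }\tau_I)+\sum_{y\text{ bad}}D^{t-1}(y)+O(\eta|I|).$$
Also $|I|-b_r|Z|\le\mathrm{bad}(I)+O(\eta|I|)$.

The subtasks are the bad atoms and the blocks in $Z$, each block with its good atom as its node. They have disjoint cores, and they are short or of smaller rank.

Put $\bar D=\frac1R\sum_{t=1}^RD^t$. Replacing $D^{t-1}(y)$ by $D^t(y)$ changes its average over $t$ by $O(\mathrm{size}(y)/R)$. So (6) yields
$$\bar D(A,I)\le\mathrm{cost}(\text{inner nodes of }\tau_I)+\sum_{\text{subtasks}}\bar D+O(\eta|I|)+O\Big(\frac{\sqrt M\,\mathrm{bad}(I)+|I|/\sqrt M}R\Big).$$
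For a short task, $\bar D=d$ is at most the cost of $\tau$ contracted to its core, plus $o(|I|)$.

Sum over all tasks. There are at most $1/W$ ranks, and the tasks of one rank have total length at most $2n$. Each inner node of $\tau$ is used at most once, since it is determined by the boundary between its children. As $D^R\le\bar D$, the output exceeds the true distance by at most
$$O\Big(\#\text{cut nodes}+M^{-1/4}n+M^{3/4}\,W\sum\mathrm{bad}(I)\Big).\tag{7}$$

**Cut nodes.** A node cut in a block of length $b_r$ has size at most $K_r$. Any fixed size lies in $\bigcup_r[\eta b_r,K_r]$ with probability at most $1/M+o(1)$. Each block boundary is crossed by at most $\eta b_r$ nodes of size below $\eta b_r$, because their sizes are distinct. So the expected number of cut nodes is $O(n/M)$.

**Bad atoms.** Let a position $p$ lie in a bad atom $y$ of a rank-$r$ task with node $x$.

First suppose $\mathrm{size}(y)<b_r/\eta$. For real $u$, let $n^{s_p(u)}$ be the size of the lowest ancestor of $p$ of size at least $\lceil n^u\rceil/\eta_i$, where $\eta_i=M^{-2i-1}$. Call the pair $(u,i)$ *exceptional* if
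$$s_p(u)-u\in(M^{-2i-1},\,2M^{-2i}].$$
At $u=\theta+rW$ this ancestor is the parent of $y$, so $(u,i)$ is exceptional.

Suppose $(u,i)$ and $(u,i')$ are both exceptional, with $i\ne i'$. Their ranges are disjoint, so the two ancestors differ. Then $p$ has an ancestor whose size lies between the two thresholds, and so is $O(n^u)$. This is the ancestor selected by the lower threshold, or lies above it, which contradicts exceptionality for large $n$.

So each $u\in[0,1]$ is exceptional for at most one $i$. Integrating over $\theta$ and averaging over $i$, the expectation of $W$ times the number of ranks in this case is at most $1/M$.

Now suppose $\mathrm{size}(y)\ge b_r/\eta$. Let $x'$ be the highest ancestor of $y$ in its component.

- If $\mathrm{size}(x')\le2K_{r+1}$, then this size lies in $[b_r,2K_{r+1}]$. The position $p$ has at most one such ancestor per component, so this happens for $O(1)$ ranks.
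- Otherwise $x$ lies between $y$ and $x'$. So $y$ is in the component of $A$, which must be nonbranching. Then $x'$ has at most one $r$-atom of its component below it. These atoms have total size $O(nK_r/K_{r+1})=o(n)$.

Thus $\mathbb E[W\sum\mathrm{bad}(I)]=O(n/M)$, and (7) has expectation $O(M^{-1/4}n)$. Take $M$ large, and apply Markov's inequality to the error and to the query count. ∎

## 5. Proof of Theorem 3

Use a grammar in Chomsky normal form. Assume that $\mathcal L$ has a word of length $n$ and that $1/\varepsilon$ is a large integer. For each fixed $p>0$ we obtain error $O(\varepsilon n)$ from $O(pn)$ queries. Letting $p$ tend to 0 slowly proves the theorem.

### 5.1 Templates

A *piece* of a parse tree is either a subtree, or the part between a node and a descendant with the same label. It has a label and occupies one or two intervals. A *template* lists the labels and intervals of disjoint pieces in some parse tree with $n$ leaves. These pieces may be replaced independently by others with the same labels and lengths.

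Given $m$, call an interval *long* if its length is at least $\varepsilon m$. For each piece of a template $\mathcal T$, take the least number of mismatches with $w$ on its long intervals, over all replacements. Let $\mathrm{val}_w(\mathcal T)$ be the sum of these numbers plus the number of positions in no long interval. This is at least the Hamming distance from $w$ to $\mathcal L$, and it is 1-Lipschitz in $w$.

**Proposition 6.** For every $\gamma\in(0,1)$ there is a random pair $(m,\mathfrak F)$ with the following properties.

- The number $m$ is bounded independently of $n$.
- $\mathfrak F$ consists of $\exp(O(\gamma n/m))$ templates whose pieces have length at most $2m$.
- Every $u\in\mathcal L$ of length $n$ has $\mathbb E\min_{\mathfrak F}\mathrm{val}_u=O(\varepsilon n)$.

Given this, cut $w$ into blocks of length $m$ and read each independently with probability $p$. The long intervals of a piece meet at most six blocks, and a block meets $O(1/\varepsilon)$ long intervals. Estimate $\mathrm{val}_w(\mathcal T)$ from the pieces whose long intervals were read completely, weighting each by the inverse of that probability.

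One block affects this unbiased estimate by $O(m/(\varepsilon p^6))$. By McDiarmid's inequality, its error exceeds $\varepsilon n$ with probability $\exp(-\Omega(\varepsilon^4p^{12}n/m))$. For small $\gamma$, a union bound covers $\mathfrak F$. Output the smallest estimate. Proposition 6, applied to a nearest $u\in\mathcal L$, and Markov's inequality give Theorem 3.

### 5.2 Choosing scales

For integers $h\mid m\mid M\mid N$, cut a sequence into *cells* of length $h$, *windows* of length $M$ and *regions* of length $N$. Put $B=M/m$ and $E=m/h$.

Given integers $q$ and $C_0$, call a window *regular* if every symbol occurring in its region satisfies two conditions. Its mean count $\mu$ per cell of the window is at least $C_0q$. Its count in each cell of the window lies in $(1\pm h/M)\mu$.

**Lemma 7.** For every alphabet size $a$ and all $C_0,s$, there is a finitely supported distribution on $(q,h,m,M,N)$ with
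$$m\ge s/\varepsilon^2,\quad B\ge1/\varepsilon,\quad E=100B/\varepsilon,\quad\log(M/q)\le\gamma B,\quad m\log N\le\varepsilon^2\gamma N,$$
such that every sufficiently long sequence has an expected fraction at most $\varepsilon$ of irregular windows.

*Proof.* Put $J=8a/\varepsilon$ and $N_0=1$. Given $N_{i-1}$, put $\theta=1/(2N_{i-1})$. Choose $B\ge1/\varepsilon$ so large that $D=BE$ satisfies $\log(DC_0/\theta)\le\gamma B$. Let $h_0\ge s/\varepsilon^2$ be a multiple of $C_0/\theta$. Put $h_j=h_0D^j$ for $j\le J'=JD^3/\theta^2$. Let $N_i$ be a sufficiently large multiple of $h_{J'}$.

Choose $1\le i\le J$ and then $0\le j<J'$ uniformly. Take $h=h_j$, $q=\theta h/C_0$ and $N=N_i$.

Fix a symbol and a uniform position. The event that the symbol occurs in the surrounding $N_i$-interval increases with $i$. So it holds at $i$ and fails at $i-1$ with probability at most $1/J$. In a window where its frequency is below $\theta$, at least half the $N_{i-1}$-intervals omit it. Such windows, in regions containing the symbol, therefore have probability at most $2/J$.

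The symbol's frequencies in the surrounding $h_j$-intervals form a reverse martingale. If its frequency in a window is at least $\theta$ and some cell deviates, the mean squared increment on that window is at least $\theta^2/D^3$. This has probability at most $D^3/(\theta^2J')=1/J$. Sum over the symbols. An incomplete final region is negligible. ∎

Choose constants $s_0<s_1<\cdots$ with $s_0$ large. Make $s_{i+1}$ exceed $N/\varepsilon$ for every $N$ that Lemma 7 can produce from $s=s_i$. The alphabet and $C_0$ are specified below and depend only on the grammar. Choose $0\le i<\varepsilon^{-2}$ uniformly, put $s=s_i$ and $K=s_{i+1}$, and draw the parameters from Lemma 7.

Fix a parse tree of $u$. Nodes of size above $K$ are *top* nodes, and the maximal other nodes are *atoms*. Two estimates hold in expectation.

1. At most $\varepsilon^2n$ nodes have size in $(s,K]$.
2. Nonbranching atoms of size above $s$ have total size $O(\varepsilon n)$.

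For the second, take the atom's highest ancestor in its component. For a given position, this ancestor has size in $(s_i,s_{i+2}]$ for only $O(1)$ values of $i$. Atoms for which it is larger have total size $O(ns_{i+1}/s_{i+2})$, as in Section 4.3.

List the nodes in preorder, visiting the smaller child first. A top node with exactly one top child is a *spine node*. Its *type* is its rule, together with the side of that child. The type of a node in an atom is its rule, together with whether the atom is a left or right child. The other $O(n/K)$ top nodes get a special type. Lemma 7 is applied to this sequence of types.

Regions containing the special type cover $O(\varepsilon n)$ nodes. A region without top nodes lies in at most two atoms. So in expectation, all but $O(\varepsilon n)$ nodes lie in one of the following:

- a regular window of a region that contains spine nodes and no special type;
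- a branching atom of size at least $\varepsilon N$.

We modify the tree in each of these places. The modified parts are disjoint and keep their lengths.

### 5.3 Regular windows

The spine nodes of such a region lie on one path. The nodes listed from one spine node up to a later one form the part of the tree between them.

Regard the set $\mathcal P$ of types in the region as grammar rules, with nonterminals tagged top, left or right. The vector of rule counts of a derivation then determines, linearly, its numbers of left and right leaves.

Let $\Lambda\subseteq\mathbb Z^{\mathcal P}$ be the lattice of vectors that produce each nonterminal as often as they consume it. Choose $C_0$ so that, for all $\mathcal P$ and $q$, every vector of $\Lambda$ is within $\ell_\infty$-distance $C_0q$ of $q\Lambda$. We use this case of Esparza's characterization of rule counts [5]:

> If $c\in\Lambda$ is strictly positive, and every nonterminal in $\mathcal P$ is reachable from $A$ by rules of $\mathcal P$, then some derivation $A\Rightarrow^*xAy$, with $x,y$ terminal, has count vector $c$.

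Fix a regular window with mean count vector $\mu$, and a label $A$ of one of its spine nodes. Every cell contains every type in $\mathcal P$, and hence a spine node labelled $A$. Let $x_A$ be the first such node in the region.

Let $c(x)$ be the count vector of the nodes preceding $x$, minus that of the nodes preceding the window. For $x$ in cell $j$, numbered from 0, regularity gives $c(x)=j\mu\pm3\mu$ coordinatewise.

Take spine nodes $x_0,x_1$ labelled $A$ in cells 0 and $E$. Choose $c^*\in c(x_A)+q\Lambda$ within $C_0q$ of $c(x_0)$. Choose $d\in q\Lambda$ within $C_0q$ of $c(x_1)-c(x_0)$. For $1\le j<B$,
$$c_j:=c^*+jd=jE\mu\pm11B\mu.$$

Take spine nodes $y_j^\pm$ labelled $A$ in cells $jE\pm20B$. Both $c_j-c(y_j^-)$ and $c(y_j^+)-c_j$ are strictly positive vectors of $\Lambda$. The reachability condition holds because the tree between $y_j^-$ and $y_j^+$ uses all of $\mathcal P$. Replace that part by two successive derivations with these count vectors.

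The total counts are unchanged, so no other leaf moves. At most $41Bh\le\varepsilon m$ leaves change for each $j$.

Put the $B-2$ pieces between the new middle nodes into the template. Each has count vector $d$, and hence length at most $2m$. They cover all but $O(\varepsilon M)$ leaves of the window. Their endpoint pairs form an arithmetic progression. Its step is divisible by $q$, and its start is congruent modulo $q$ to the ends of the original span of $x_A$.

### 5.4 Branching atoms

Fix a derivation $A\Rightarrow^*xAyAz$ and put $c=|xyz|$. Let $\mathcal N$ be the set of lengths of words derived from $A$. The set $\mathcal N+c$ is closed under addition. So, for some $g$, the set $\mathcal N$ lies in the class $-c \bmod g$ and contains all large members of that class.

Let $\mathcal S=\{(|x'|,|y'|):A\Rightarrow^*x'Ay'\}$. It is closed under addition, so its image $\Gamma$ in $(\mathbb Z/g)^2$ is a group. It contains $(|xy|+\ell,|z|)$ and $(|x|,|yz|+\ell)$ for all $\ell\in\mathcal N$. Adding $g$ pairs of each kind gives every pair of large multiples of $g$. Hence
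$$\mathcal S\text{ contains every pair of large integers whose residue lies in }\Gamma.\tag{8}$$

Consider an atom labelled $A$ of size at least $\varepsilon N\ge m/\varepsilon$. Let $m'$ be the least member of $\mathcal N$ that is at least $m$. Rebuild the atom by repeatedly applying $A\Rightarrow^*xAyAz$ to the last $A$, giving each first copy a *slot* of length $m'$. Stop when the remaining length is in $[m,3m)$. That length is in $\mathcal N$.

The slots depend only on $A$ and the span, and they cover all but an $O(\varepsilon)$ fraction of it. Put them into the template. It remains to fill most slots so that they nearly agree with $u$.

Let a slot be at distances $(a,b)\in\mathcal S$ from the ends of the atom. Let $I$ be the slot without its first and last $\varepsilon m$ positions. In the original tree, let $v$ be the lowest node whose span contains $I$. Let $\nu$ count the proper descendants of $v$ whose spans meet $I$ without lying in it.

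At most $2s$ of these descendants have size at most $s$. Each has an end in $I$, so a node is counted for at most two slots. Thus the expected sum of $\nu$ over all slots is $O(\varepsilon^2n)$.

Replace the derivation from the atom's root to $v$ by one of bounded length, keeping both side lengths modulo $g$. Likewise shorten each maximal subtree below $v$ that is disjoint from $I$. This shows that $A$ derives a word $x'u_Iy'$ with
$$|x'|,|y'|=O(\nu+1),\qquad(|x'|,|y'|)\equiv(a+\varepsilon m,\,b+\varepsilon m)\pmod g.$$
For all but $O(\varepsilon n/m)$ slots in expectation, both lengths are at most $\varepsilon m/2$. The missing lengths $(\varepsilon m-|x'|,\,\varepsilon m-|y'|)$ are then large and have residue $-(a,b)\in\Gamma$. By (8), the slot can be filled so as to agree with $u$ on $I$. Fill the other slots arbitrarily.

### 5.5 Counting

The resulting template has $O(n/m)$ pieces, so its intervals that are not long cover $O(\varepsilon n)$ positions. Altogether $\mathbb E\,\mathrm{val}_u=O(\varepsilon n)$.

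Let $\mathfrak F$ contain all templates obtained in this way, over all $u$, for the chosen parameters. Each is determined by two sets of data.

1. The labels and original spans of the large atoms and of the nodes $x_A$. These are $O(n/(\varepsilon N))$ nested or disjoint intervals. Their sorted endpoints and a bracket sequence describe them in $O(n\log N/(\varepsilon N))$ bits.
2. For each $x_A$, at most $N/M$ progressions. Their starts form a monotone sequence in a grid of side $O(N/q)$, and each step has $O((m/q)^2)$ possibilities. In total this takes $O((n/M)\log(M/q))$ bits.

By Lemma 7, both quantities are $O(\gamma n/m)$. This proves Proposition 6 and Theorem 3. ∎

## References

1. N. Alon, M. Krivelevich, I. Newman, M. Szegedy. Regular languages are testable with a constant number of queries. *SIAM J. Comput.* 30, 2001.
2. A. Andoni, R. Krauthgamer, K. Onak. Polylogarithmic approximation for edit distance and the asymmetric query complexity. FOCS 2010.
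3. T. Batu, F. Ergün, J. Kilian, A. Magen, S. Raskhodnikova, R. Rubinfeld, R. Sami. A sublinear algorithm for weakly approximating edit distance. STOC 2003.
4. O. Ben-Eliezer, C. Canonne. Improved bounds for testing forbidden order patterns. SODA 2018.
5. J. Esparza. Petri nets, commutative context-free grammars, and basic parallel processes. *Fundam. Inform.* 31, 1997.
6. E. Fischer, F. Magniez, T. Starikovskaya. Improved bounds for testing Dyck languages. SODA 2018.
7. Y. Freund, R. Schapire. A decision-theoretic generalization of on-line learning and an application to boosting. *JCSS* 55, 1997.
8. M. Giles. Multilevel Monte Carlo path simulation. *Oper. Res.* 56, 2008.
9. E. Goldenberg, T. Kociumaka, R. Krauthgamer, B. Saha. Gap edit distance via non-adaptive queries: simple and optimal. FOCS 2022.
10. T. Jackman, D. Palit, S. Raskhodnikova. Query complexity of testing structured parenthesis languages. arXiv:2609.37431.
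11. X. Mao, A. Rubinstein. Approximation schemes for edit distance and LCS in quasi-strongly subquadratic time. arXiv:2603.29702.
12. OpenAI. An almost-linear approximation scheme for edit distance. Preprint, github.com/openai/math, September 2026.
13. A. Rakhlin, K. Sridharan. Online learning with predictable sequences. COLT 2013.
14. H. Strauss. Near-optimal bounds for testing residual-string equality and parenthesis languages. arXiv:2609.35746.
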